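\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\gk}{\mathfrak k}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Pseudoconcave frame bundles and the Jouanolou trick}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a simply connected compact K\"ahler manifold and $W$ a semistable vector bundle of degree zero on $X$. We prove that, away from a subset of codimension at least two, the frame bundle of $W$ has a reduction on which all plurisubharmonic functions are constant.

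We deduce that the Jouanolou trick fails for compact K\"ahler manifolds: no affine bundle over a very general K3 surface or hyperk\"ahler manifold has Stein total space. Among the compact K\"ahler surfaces of algebraic dimension zero, those carrying a Stein affine bundle are exactly the ones bimeromorphic to a finite quotient of a torus.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{Jou}, J.-P. Jouanolou extended algebraic K-theory from affine to quasi-projective schemes by means of a construction that now bears his name. For complex manifolds it gives the following:

\begin{theorem}
Every quasi-projective manifold is the base of a holomorphic affine bundle with Stein total space.
\end{theorem}

L\'arusson \cite{Lar} brought this construction into Oka theory. In the terminology of Forstneri\v c and L\'arusson, a complex manifold is \emph{very good} if it carries such a bundle, and \emph{good} if it is the image of an Oka map from a Stein manifold. They ask whether all complex manifolds are good, or even very good \cite[Problem H]{FL}. Campana and Winkelmann ask for a Stein manifold mapping to the given one with fibres $\C^m$, and single out the compact K\"ahler case \cite[Question 3.3]{CW}.

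This paper answers the question about affine bundles in the negative for compact K\"ahler manifolds.

A K\"ahler class defines an affine bundle modelled on $\Omega_X$, studied by Greb and Wong \cite{GW}. It is Stein for every complex torus, so projectivity is not necessary. In the other direction, a theorem of H\"oring and Peternell \cite{HP21} implies that if an affine bundle modelled on $V$ is Stein, then $V^*$ is pseudoeffective. This rules out particular bundles, such as the one of Greb and Wong on a projective K3 surface. It cannot rule out all of them, since $V\oplus V^*$ is pseudoeffective for every $V\neq0$. We will prove:

\begin{theorem}\label{thm:main}
Let $X$ be a compact K\"ahler manifold of positive dimension with finite fundamental group. Assume that, for some K\"ahler class, all holomorphic line bundles on $X$ have degree zero.

Then no holomorphic fibre bundle over $X$ with linear algebraic structure group has Stein total space. In particular, $X$ is not very good.
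\end{theorem}

The hypotheses hold for all K3 surfaces and irreducible hyperk\"ahler manifolds of Picard number zero. We are not aware of an earlier compact example in the literature. For surfaces without meromorphic functions we obtain a complete answer:

\begin{theorem}\label{thm:surfaces}
Let $X$ be a compact K\"ahler surface of algebraic dimension zero.

Then the following are equivalent:
\begin{itemize}
\item $X$ is very good;
\item $X$ is bimeromorphic to the quotient of a complex torus by a finite group.
\end{itemize}
\end{theorem}

Kusakabe and Matsumura \cite{KM} have recently shown that Kummer surfaces of algebraic dimension zero are not elliptic in the sense of Gromov. These surfaces are very good by Theorem \ref{thm:surfaces}, so the obstruction found here differs from theirs. We do not decide whether the manifolds of Theorem \ref{thm:main} are good, nor whether they carry Stein $\C^m$-fibrations without an algebraic structure group.

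\medskip
The plan is the following. Section 2 recalls classical facts on pseudoconcave sets, and introduces a concavity property of manifolds, called tightness, which forces plurisubharmonic functions to be constant.

In Section 3 we study when tightness passes to a principal bundle with abelian structure group. If it does not, the total space carries a plurisubharmonic function that is linear along the fibres.

Section 4 contains the main step: a semistable sheaf of degree zero becomes trivial on a tight manifold. We treat its graded object with Hermite--Einstein metrics, and then add the extensions one at a time.

The last section derives Theorems \ref{thm:main} and \ref{thm:surfaces} and gives examples.

\section{Pseudoconcave sets}

\subsection{Standard properties}

Manifolds are connected, and plurisubharmonic (psh) functions are not identically $-\infty$.

\begin{definition}
A closed subset $E$ of a complex manifold $M$ is \emph{pseudoconcave} if $D\setminus E$ is pseudoconvex, or empty, for every coordinate ball $D\subseteq M$.
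\end{definition}

This is a local condition. The usual properties of pseudoconvex open sets \cite[Section 2.6]{Hor} give:
\begin{itemize}
\item[(P1)] the inverse image of a pseudoconcave set under a holomorphic map is pseudoconcave;
\item[(P2)] the closure of any union of pseudoconcave sets is pseudoconcave;
\item[(P3)] the intersection of a decreasing sequence of pseudoconcave sets is pseudoconcave, and hence so is
$$\limsup E_j=\bigcap_k\overline{\bigcup_{j\geq k}E_j}$$
for any sequence of pseudoconcave sets $E_j$;
\item[(P4)] if $u$ is psh, then $\{u\geq c\}$ is pseudoconcave.
\end{itemize}
We need two more properties:
\begin{itemize}
\item[(P5)] if $p:M'\to M$ is a holomorphic fibre bundle and $E\subseteq M'$ is pseudoconcave, so is $\overline{p(E)}$;
\item[(P6)] if $A\subsetneq M$ is analytic and $E$ is pseudoconcave in $M\setminus A$, then its closure is pseudoconcave in $M$.
\end{itemize}
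In a local trivialization, $p(E)$ is the union of the sets $s^{-1}(E)$ over all constant sections $s$, so (P5) follows from (P1) and (P2). Property (P6) is the theorem of Grauert and Remmert on thin sets of boundary points \cite{GR}; see also \cite{Ueda}.

\subsection{Tight manifolds}

The next notion is in the spirit of Andreotti's pseudoconcavity \cite{And}.

\begin{definition}
A complex manifold $M$ is \emph{tight} if some compact set $Q\subseteq M$ meets every nonempty pseudoconcave subset of $M$. We call $Q$ a \emph{core}.
\end{definition}

If $u$ is psh on $M$, then (P4) gives $u\leq\max_Q u$. By the maximum principle we get:

\begin{lemma}\label{lem:liouville}
On a tight manifold all psh functions, and hence all holomorphic functions, are constant.
\end{lemma}

\subsection{Basic examples}\label{sec:examples}

Compact manifolds are tight. By (P5), a connected holomorphic fibre bundle with compact fibre over a tight manifold is tight.

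\begin{lemma}\label{lem:codim2}
Let $X$ be a compact complex orbifold and $A\subset X$ an analytic subset of codimension at least two containing the orbifold locus. Then $X\setminus A$ is tight.
\end{lemma}

\begin{proof}
Otherwise there are nonempty pseudoconcave sets $E_j\subset X\setminus A$ that leave every compact set. They accumulate at some point of $A$. Pull them back to a uniformizing ball $D$ at this point, and let $E$ be the $\limsup$ of their closures. By (P6) and (P3), $E$ is a nonempty pseudoconcave subset of $D$. It lies in an analytic set of codimension at least two, so all holomorphic functions on $D\setminus E$ extend to $D$. This is impossible, since $D\setminus E$ is pseudoconvex.
\end{proof}

\section{Principal bundles over tight manifolds}

\subsection{Abelian structure groups}

Throughout this section $M$ is tight, and $p:M'\to M$ is a holomorphic principal bundle with group $N=\C^r$ or $N=(\C^*)^r$. All groups act on the right.

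Fix a compact neighbourhood $Q$ of a core of $M$, with interior $Q^\circ$. By (P5),
\begin{equation}\label{eq:meet}
\text{every nonempty pseudoconcave subset of $M'$ meets $p^{-1}(Q^\circ)$.}
\end{equation}
The quotient $N_\R$ of $N$ by its maximal compact subgroup is a real vector space, on which we fix a scalar product. A partition of unity gives a smooth map $h:M'\to N_\R$ with $h(xn)=h(x)+[n]$. Its restriction to $p^{-1}(Q)$ is proper.

Let $\ell:N\to\R$ be a continuous homomorphism. We say that a function $\Psi$ on $M'$ has \emph{slope} $\ell$ if $\Psi(xn)=\Psi(x)+\ell(n)$ for all $x$ and $n$.

\begin{proposition}\label{prop:slope}
If $M'$ is not tight, it carries a psh function of nonzero slope.
\end{proposition}

\begin{proof}
For each $j$ there is a nonempty pseudoconcave set $E_j$ disjoint from the compact set $p^{-1}(Q)\cap\{|h|\leq j\}$. By \eqref{eq:meet}, the set $E_j\cap p^{-1}(Q)$ is nonempty. Let $x_j$ minimize $|h|$ on it, and write
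$$h(x_j)=r_je_j=[n_j],\qquad r_j>j,\quad |e_j|=1,\quad n_j\in N.$$
Passing to a subsequence, we may assume that $e_j\to e$ and $x_jn_j^{-1}\to x_\infty$.

The pseudoconcave set $E=\limsup E_jn_j^{-1}$ contains $x_\infty$. A point $y\in E_jn_j^{-1}$ lying over $Q$ satisfies $|h(y)+r_je_j|\geq r_j$, that is,
$$2\langle h(y),e_j\rangle+|h(y)|^2/r_j\geq0 .$$
Hence $\langle h,e\rangle\geq0$ on $E\cap p^{-1}(Q^\circ)$.

Put $\ell(n)=\langle[n],e\rangle$, and for $t\in\R$ let $E^t$ be the closure of $\bigcup_{\ell(n)\geq t}En$. These sets are pseudoconcave and decrease with $t$, and $E^tn=E^{t+\ell(n)}$. On $E^t\cap p^{-1}(Q^\circ)$ we have $\langle h,e\rangle\geq t$. Thus $\bigcap_tE^t$ misses $p^{-1}(Q^\circ)$, and it is empty by (P3) and \eqref{eq:meet}. We may therefore define
$$\Psi(x)=\inf\{t: x\notin E^t\}\in[-\infty,+\infty).$$
This function has slope $\ell$. Moreover $\{\Psi<t\}=M'\setminus E^t$, so $\Psi$ is upper semicontinuous and $\Psi(x_\infty)\geq0$.

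Choose a holomorphic homomorphism $\gamma:\C\to N$ with $\ell(\gamma(w))=\re w$. For a coordinate ball $D\Subset M'$, the set
$$\{(x,w)\in D\times\C:\ \Psi(x)+\re w<0\}=\{(x,w): x\gamma(w)\notin E^0\}$$
is pseudoconvex by (P1). Its boundary distance in the direction of $w$ is $-\Psi(x)-\re w$, and minus the logarithm of this distance is psh or identically $-\infty$. The same then holds for $-s\log(1-\Psi/s)$ on $D$, for all large $s$. These functions decrease to $\Psi$ as $s\to\infty$, so $\Psi$ is psh.
\end{proof}

\subsection{Compact symmetries}

In the rest of this section $N=\C^r$.

\begin{lemma}\label{lem:symmetry}
Let a compact connected Lie group $K$ act smoothly on $M'$ by biholomorphisms. Assume that $(xn)k=(xk)n^k$, where $n\mapsto n^k$ is a linear action on $N$ with no nonzero fixed vector.

If $M'$ is not tight, there are a holomorphic function $f$ on $M'$ and $0\neq\lambda\in N^*$ such that $f(xn)=f(x)+\lambda(n)$.
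\end{lemma}

\begin{proof}
Let $\Psi$ be psh of slope $\re\lambda\neq0$, and put $\Psi_k(x)=\Psi(xk)$. The slope of the psh function $\int_K\Psi_k\,dk$ is $K$-invariant, hence zero. So this function descends to $M$, and it is constant.

The positive currents $\ddb\Psi_k$ depend continuously on $k$ and have zero average. Hence they vanish, and $\Psi$ is pluriharmonic. As $K$ is connected, the closed form $d^c\Psi$ is cohomologous to its average, which is zero. Therefore $\Psi=\re f$ with $f$ holomorphic. The holomorphic function $f(xn)-f(x)-\lambda(n)$ has zero real part and vanishes for $n=0$, so it is zero.
\end{proof}

\subsection{Central commutators}

Functions of a given slope satisfy a Harnack inequality. Consider the compact set $\widetilde Q=p^{-1}(Q)\cap\{h=0\}$.

\begin{lemma}\label{lem:harnack}
For each $\ell$ and each compact set $S\subset M'$ there is a constant $C$ such that $\sup_S\Psi\leq\sup_{\widetilde Q}\Psi+C$ for all psh functions $\Psi$ of slope $\ell$.
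\end{lemma}

\begin{proof}
The supremum over $\widetilde Q$ is finite, because $\widetilde QN$ has nonempty interior. If the lemma fails, there are $\Psi_j$ of slope $\ell$ with $\Psi_j\leq0$ on $\widetilde Q$ and $\sup_S\Psi_j\geq j$. These functions are locally uniformly bounded above on $p^{-1}(Q^\circ)$. So the pseudoconcave set $\limsup\{\Psi_j\geq j\}$ meets $S$ and misses $p^{-1}(Q^\circ)$, contrary to \eqref{eq:meet}.
\end{proof}

\begin{lemma}\label{lem:commutator}
Assume that the action of $N$ on $M'$ extends to a holomorphic action of a unipotent group $U$, and that $N$ is central in $U$ and contained in $[U,U]$. Then $M'$ is tight.
\end{lemma}

\begin{proof}
Let $\Psi$ be psh of slope $\ell$, and put $c(u)=\sup_{x\in\widetilde Q}\Psi(xu)$ for $u\in U$. As $N$ is central, all the functions $x\mapsto\Psi(xu)$ have slope $\ell$.

Let $\Sigma$ be a compact symmetric neighbourhood of $1$ in $U$. Lemma \ref{lem:harnack}, with $S=\widetilde Q\Sigma$, gives $c(su)\leq c(u)+C$ for all $s\in\Sigma$ and $u\in U$. Hence $c(u)\leq c(1)+C|u|$, where $|u|$ is the word length with respect to $\Sigma$.

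Elements $n\in[U,U]$ satisfy $|n^m|=O(\sqrt m)$, see \cite{Gui}. For $n\in N$ we also have $c(n^m)=c(1)+m\ell(n)$. Thus $\ell\leq0$ on $N$, so $\ell=0$. We conclude by Proposition \ref{prop:slope}.
\end{proof}

\section{Semistable sheaves}

\subsection{The holonomy bundle}\label{sec:setup}

In this section $(X,\omega)$ is either a compact K\"ahler manifold of dimension at least two, or a compact K\"ahler orbifold of dimension two with isolated singularities. Near a singular point we work in a uniformizing chart. We assume that $X_{\rm reg}$ is simply connected.

Let $W$ be a semistable reflexive sheaf of degree zero on $X$. Choose a Jordan--H\"older filtration by saturated subsheaves. Let $\cE$ be the direct sum of the reflexive hulls of its graded pieces, which are stable of degree zero. Fix an analytic set $A$ of codimension at least two, outside which $X$ is smooth and the filtration is one of vector bundles by subbundles.

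The manifold $X^\circ=X\setminus A$ is simply connected, and it is tight by Lemma \ref{lem:codim2}. Since $A$ has real codimension at least four,
\begin{equation}\label{eq:H2}
H^2(X,\R)\longrightarrow H^2(X^\circ,\R)\quad\text{is injective.}
\end{equation}
The $\varepsilon$-neighbourhood of $A$ has volume $O(\varepsilon^4)$. So there are smooth functions $0\leq\chi_\varepsilon\leq1$, compactly supported in $X^\circ$ and equal to $1$ outside this neighbourhood, with
\begin{equation}\label{eq:cutoff}
\|d\chi_\varepsilon\|_{L^2}\to0,\qquad \|\Delta\chi_\varepsilon\|_{L^2}\leq C .
\end{equation}

A stable reflexive sheaf has a Hermite--Einstein metric that is smooth wherever the sheaf is locally free and has square integrable curvature. This is the theorem of Bando and Siu \cite{BS}. On an orbifold surface reflexive sheaves are locally free in the charts, and it is the orbifold Uhlenbeck--Yau theorem \cite{Fau}. Hence $\cE$ has a metric, with orthogonal summands, whose curvature $R$ satisfies
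\begin{equation}\label{eq:HE}
\Lambda_\omega R=0,\qquad |R|\in L^2 .
\end{equation}

Let $K$ be the closure of its holonomy group on $X^\circ$. It is compact and connected. Let $H$ be the complexification of $K$, and $P_K\subseteq P_H$ the corresponding parallel reductions of the frame bundle of $\cE|_{X^\circ}$. The bundle $P_H$ is holomorphic, since the horizontal spaces of a Chern connection are complex. We regard $R$ as a form on $P_K$ with values in the Lie algebra $\gk$.

\begin{lemma}\label{lem:span}
If $a\in\gk^*$ and $\langle a,R\rangle=0$ on $P_K$, then $a=0$.
\end{lemma}

\begin{proof}
By the Ambrose--Singer theorem, $a$ vanishes on the Lie algebra of the holonomy group. This group is dense in $K$, so its Lie algebra contains $[\gk,\gk]$. Thus $a$ lies in $\mathrm{Hom}(K,S^1)\otimes\R$, and in the kernel of the first Chern class map from this space to $H^2(X^\circ,\R)$. This map is defined over $\mathbb Q$. If $a\neq0$, its kernel therefore contains a nontrivial character $b$.

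The curvature of the line bundle attached to $b$ is closed and primitive, hence coclosed, and it is square integrable. By \eqref{eq:cutoff} it is weakly closed and coclosed on $X$, hence harmonic. By \eqref{eq:H2} it is exact, so it vanishes. As $X^\circ$ is simply connected, $b$ is trivial on the holonomy group, and hence on $K$. This is a contradiction.
\end{proof}

\subsection{The reductive part}

Fix a Borel subgroup $B=T\ltimes N_B$ of $H$ such that $T_K=T\cap K$ is a maximal torus of $K$. The flag bundle
$$F=P_H/B=P_K/T_K$$
is tight by Section \ref{sec:examples}. The next proof shows that no nonzero real weight defines a pseudoeffective class on $F$. It is a counterpart of the non-pseudoeffectivity theorems for stable bundles of Nakayama \cite{Nak} and of H\"oring and Peternell \cite{HP19}.

\begin{lemma}\label{lem:torus}
The manifold $P_H/N_B$ is tight.
\end{lemma}

\begin{proof}
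Suppose it is not. Proposition \ref{prop:slope}, applied to the $T$-bundle $P_H/N_B\to F$, gives a psh function $\Psi$ of slope $\ell\neq0$. Let $\Psi_0$ be the smooth function of slope $\ell$ that vanishes on the image of $P_K$. Both $\varphi=\Psi-\Psi_0$ and $\theta=\ddb\Psi_0$ descend to $F$, and
$$\theta+\ddb\varphi\geq0 .$$
The form $\theta$ is a real combination of curvatures of the line bundles attached to the characters of $T$. Its restriction to the horizontal space at the class of $q\in P_K$ is therefore $\langle a,R_q\rangle$, for a nonzero $a\in\gk^*$ determined by $\ell$. By \eqref{eq:HE}, this restriction has zero trace.

\smallskip
\emph{Step 1: the positive part of $m(x)=\sup_{F_x}\varphi$ is in $L^2(X^\circ)$.}
Near a point of $A$, choose a closed polydisc with coordinates $(z_1,z')$ whose face $|z_1|=1$ misses $A$. Over this face $\varphi\leq C_0$. For almost every $z'$, the closed disc $D=\{|z_1|\leq1\}\times\{z'\}$ misses $A$. Let $b$ solve
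$$\ddb b=-C_1(1+|R|^2)^{1/2}\,i\,dz_1\wedge d\bar z_1\ \text{ on }D,\qquad b|_{\partial D}=0 .$$
We choose $C_1$, independently of $z'$, so that $\theta+\ddb b$ is negative on the horizontal lines of $F|_D$.

Through any point over the interior of $D$, take a small holomorphic curve in $F|_D$ that is horizontal at this point. On this curve $\varphi-b$ is strictly subharmonic or identically $-\infty$. So $\varphi-b$ has no finite maximum over the interior of $D$, and $m\leq C_0+b$ on $D$. Since $\|b\|_{L^2(D)}\leq C\|1+|R|\|_{L^2(D)}$, the claim follows from \eqref{eq:HE} and Fubini's theorem.

\smallskip
\emph{Step 2: the horizontal Laplacian.}
Let $Lf$ denote the trace of the horizontal part of $\ddb f$. Let $v_j$ be the horizontal lifts of the coordinate fields $\partial/\partial z_j$. We have
$$\partial\bar\partial f(v_j,\bar v_k)=v_j\bar v_kf-[v_j,\bar v_k]^{0,1}f ,$$
and $\sum\omega^{j\bar k}[v_j,\bar v_k]=0$ by \eqref{eq:HE}. Hence $L=\sum\omega^{j\bar k}v_j\bar v_k$. Parallel transport preserves the invariant probability measure of the fibres $K/T_K$. So averaging over the fibres transforms $L$ into the Laplacian $\Delta=\Lambda_\omega\ddb$.

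Put $g(t)=\log(1+e^t)$ and $\sigma(t)=2\arctan e^{t/2}$, so that $g'>0$ and $g''=(\sigma')^2$. Locally, $\varphi$ is the decreasing limit of smooth functions $\varphi_j$ with $\theta+\ddb\varphi_j\geq0$. These satisfy $L\varphi_j\geq0$, and therefore
\begin{equation}\label{eq:chain}
L(g\circ\varphi_j)\geq|\partial_{\rm hor}(\sigma\circ\varphi_j)|^2 .
\end{equation}
It follows that $L(g\circ\varphi)$ is a positive measure.

\smallskip
\emph{Step 3: $\varphi$ is constant.}
Let $u$ be the fibre average of $g\circ\varphi$. Then $u\in L^2$ by Step 1, and $\Delta u\geq0$ by Step 2. Since the supports of the functions $\Delta\chi_\varepsilon$ shrink to $A$, the bound \eqref{eq:cutoff} gives
$$\int\chi_\varepsilon\,\Delta u=\int u\,\Delta\chi_\varepsilon\longrightarrow0 .$$
Hence $\Delta u=0$, and so $L(g\circ\varphi)=0$. By \eqref{eq:chain}, the horizontal derivatives of $\sigma\circ\varphi_j$ tend to zero in $L^2_{\rm loc}$. Thus those of the bounded function $\sigma\circ\varphi$ vanish.

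Decompose $\sigma\circ\varphi$ along the fibres by the Peter--Weyl theorem. Each component is a parallel section of a vector bundle associated with $P_K$, so it is given by a $K$-fixed vector. Therefore $\sigma\circ\varphi$ is constant almost everywhere, and so is $\varphi$.

\smallskip
We obtain $\theta\geq0$. Its horizontal part has zero trace, so it vanishes. Thus $\langle a,R\rangle=0$, contradicting Lemma \ref{lem:span}.
\end{proof}

\begin{proposition}\label{prop:reductive}
The manifold $P_H$ is tight.
\end{proposition}

\begin{proof}
The finite dimensional irreducible $H$-submodules of $\cO(P_H)$ span a dense subspace, by the Peter--Weyl theorem. Each has a nonzero $N_B$-invariant vector, and this is a constant function by Lemmas \ref{lem:torus} and \ref{lem:liouville}. Hence $\cO(P_H)=\C$.

Choose normal subgroups $N_B=N_0\supset N_1\supset\dots\supset N_s=1$ of $B$ such that each $N_j/N_{j+1}$ is a line on which $T$ acts by a root. If $P_H/N_j$ is tight, Lemma \ref{lem:symmetry} applies to $P_H/N_{j+1}\to P_H/N_j$ with the compact group $T_K$. As $P_H/N_{j+1}$ has no nonconstant holomorphic function, it is tight. We conclude by induction.
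\end{proof}

\subsection{Additive characters}

We have $H^1(X,\cO_X)=0$ by Hodge theory. However $H^1(X^\circ,\cO)$ may be infinite dimensional, so principal $\C$-bundles on $X^\circ$ need a separate argument.

\begin{lemma}\label{lem:additive}
Let $Z\to X^\circ$ be a holomorphic principal $\C$-bundle. Assume that there is a psh function $\Psi$ on $P_H\times_{X^\circ}Z$ with $\Psi(q,z+w)=\Psi(q,z)+\re w$. Then $Z$ is trivial.
\end{lemma}

\begin{proof}
Let $\cH$ be the sheaf of real pluriharmonic functions, so that
\begin{equation}\label{eq:ph}
0\to i\R\to\cO\xrightarrow{\ \re\ }\cH\to0
\end{equation}
is exact. The pluriharmonic functions of slope $\re w$ on $Z$ form an $\cH$-torsor $\cS$ on $X^\circ$. Its class comes from $H^1(X^\circ,\cO)$, so it maps to zero in $H^2(X^\circ,i\R)$.

We claim that $\cS$ extends to a torsor on $X$. Pluriharmonic functions extend across $A$. So it suffices to find a section of $\cS$ on $D\setminus A$, for a small ball $D$ around each point of $A$. Let $A'\subseteq A$ be the set where $\cE$ is not locally free in the charts. It has codimension at least three, and it is empty if $X$ is a surface.

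Suppose first that $D$ misses $A'$. The connection is smooth on $D$, so the parallel reduction $P_H$ extends over $D$. Choose a holomorphic section $s$ of it such that $\psi=\Psi(s,\cdot)$ is not identically $-\infty$. Then $\ddb\psi$ is the pull-back of a closed positive $(1,1)$-current on $D\setminus A$. Such currents extend across analytic sets of codimension at least two \cite{Har}, so this one equals $\ddb u$ with $u$ psh on $D$. Now $\psi-u$ defines a section of $\cS$. At an orbifold point we average it over the local group.

We have thus extended $\cS$ to $X\setminus A'$. For a ball $D$ around a point of $A'$, we have $H^2(D\setminus A',\R)=0$, and $H^1(D\setminus A',\cO)=0$ by Scheja's theorem \cite{Sche}. Hence $H^1(D\setminus A',\cH)=0$, which proves the claim.

By \eqref{eq:H2}, the class of the extended torsor maps to zero in $H^2(X,i\R)$. Since $H^1(X,\cO_X)=0$, the sequence \eqref{eq:ph} shows that $\cS$ has a global section. As $Z$ is simply connected, this section is $\re f$ with $f$ holomorphic on $Z$. Then $f(z+w)=f(z)+w$, so $f$ trivializes $Z$.
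\end{proof}

\subsection{From the graded object to the sheaf}

Consider the frames of $W|_{X^\circ}$ that are adapted to the filtration and induce a frame in $P_H$. They form a principal bundle with group $H\ltimes U_0$, where $U_0$ is the unipotent radical of the stabilizer of the filtration. Among its holomorphic reductions to subgroups
$$G=H\ltimes U,\qquad U\subseteq U_0\ \text{algebraic and normalized by }H,$$
choose one, $P$, with $\dim U$ minimal. Passing to a minimal reduction is a familiar device from Tannakian theory. The quotient $P/U=P_H$ is tight by Proposition \ref{prop:reductive}, and we will lift this property to $P$.

Let $U_1$ be the intersection of the kernels of the $H$-invariant algebraic homomorphisms $\chi:U\to\C$. Then $G/U_1=H\times\C^r$. Suppose that $P/U_1$ is not tight. By Proposition \ref{prop:slope} it carries a psh function of slope $\re\chi$, for some $\chi\neq0$. This function descends to $P_H\times_{X^\circ}Z$, where $Z=P/(H\ltimes\ker\chi)$. By Lemma \ref{lem:additive}, $Z$ has a section. So $P$ reduces to $H\ltimes\ker\chi$, contrary to minimality. Hence $P/U_1$ is tight.

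A composition series of the $G$-module $\mathrm{Lie}(U_1)$ gives normal subgroups
$$U_1\supset U_2\supset\dots\supset U_s=1$$
of $G$. Each quotient $U_j/U_{j+1}$ is central in $U/U_{j+1}$ and is an irreducible $H$-module.

\begin{lemma}
If $P/U_j$ is tight, so is $P/U_{j+1}$.
\end{lemma}

\begin{proof}
Put $N=U_j/U_{j+1}$, $\bar U=U/U_{j+1}$ and $M'=P/U_{j+1}$.

Suppose first that $H$ acts trivially on $N$, so that $N$ is a line. If $N$ were not contained in $[\bar U,\bar U]$, it would be a direct summand of the $H$-module $\bar U/[\bar U,\bar U]$. Some $H$-invariant $\chi$ would then be nonzero on $U_j\subseteq U_1$, which is absurd. So Lemma \ref{lem:commutator} applies, and $M'$ is tight.

In the remaining case, $K$ has no nonzero fixed vector in $N$. Let $\mathcal A$ be the space of holomorphic functions $f$ on $M'$ such that $f(xn)=f(x)+\lambda(n)$ for some $\lambda\in N^*$. It is a $G$-module, and $\mathcal A/\C$ embeds in $N^*$ by Lemma \ref{lem:liouville}. Suppose that $M'$ is not tight. Then Lemma \ref{lem:symmetry} and irreducibility give $\mathcal A/\C=N^*$.

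Evaluation defines a $G$-equivariant holomorphic map from $P$ to the affine space $\{\xi\in\mathcal A^*:\xi(1)=1\}$. On this space $U$ acts transitively by translations, and the reductive group $H$ has a fixed point. The inverse image of this point is a reduction of $P$ to $H\ltimes U'$, where $U'\subsetneq U$ is the kernel of the action. This contradicts minimality.
\end{proof}

By induction, we have proved:

\begin{theorem}\label{thm:tight}
Let $(X,\omega)$ be as in Section \ref{sec:setup}, and let $W$ be a semistable reflexive sheaf of degree zero on $X$.

Then, for every sufficiently large analytic set $A$ of codimension at least two, the frame bundle of $W|_{X\setminus A}$ has a holomorphic reduction $P$ whose total space is tight. In particular, $W$ pulls back to a trivial bundle on $P$, and all psh functions on $P$ are constant.
\end{theorem}

\section{Affine bundles}

\subsection{The obstruction}

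\begin{proof}[Proof of Theorem \ref{thm:main}]
The hypothesis on degrees forces $\dim X\geq2$. It passes to the universal cover, since a line bundle on a finite cover has the same degree as its norm. Finite covers of Stein manifolds are Stein, so we may assume that $X$ is simply connected. All torsion free sheaves on $X$ have degree zero, so all of them are semistable.

Let $Z\to X$ be associated with a principal bundle $\Pi$ under an algebraic group $G\subseteq\GL_m$, and let $V$ be the associated vector bundle of rank $m$. By Chevalley's theorem, $G$ is the stabilizer of a line in a representation $\rho$ of $\GL_m$. Thus the reduction $\Pi$ of the frame bundle of $V$ is determined by a line subbundle $L\subseteq\rho(V)$.

Apply Theorem \ref{thm:tight} to $W=V\oplus L$. Since $\cO(P)=\C$, every morphism between trivial bundles on $P$ is constant. In particular, the pull-backs of the summands $V$ and $L$ are trivial, and the inclusion $L\subseteq\rho(V)$ becomes constant. So $\Pi$ pulls back to a trivial bundle on $P$.

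It follows that the nonconstant map $P\to X$ lifts to a holomorphic map $P\to Z$. All holomorphic functions on $Z$ are constant on its image, so $Z$ is not Stein.
\end{proof}

\subsection{Constructions of Stein affine bundles}

An affine bundle modelled on a vector bundle $V$ can be written as $Z=\epsilon^{-1}(1)$ for an extension
\begin{equation}\label{eq:ext}
0\to V\to W\xrightarrow{\ \epsilon\ }\cO\to0 .
\end{equation}
Over a Stein space the extension splits, so $Z$ is Stein. We use the term very good also for reduced complex spaces. The first two statements below are classical, compare \cite{GW} and \cite{Jou}. The third uses Weil restriction.

\begin{lemma}\label{lem:good}
\begin{enumerate}
\item Complex tori are very good.
\item If $\cF$ is a vector bundle on a very good space $X$, every closed subspace of $\mathbb P(\cF)$ is very good.
\item If $q:Y\to X$ is finite, flat and surjective, and $Y$ is very good, then so is $X$.
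\end{enumerate}
\end{lemma}

\begin{proof}
(1) For a torus $\C^n/\Lambda$, the linear map $\Lambda\otimes\C\to\C^n$ induces an affine bundle with total space $(\Lambda\otimes\C)/\Lambda\cong(\C^*)^{2n}$.

(2) The rank one projectors form a closed subspace $J$ of the total space of $\mathrm{End}(\cF)$, and $J\to\mathbb P(\cF)$ is an affine bundle. Let $Z\to X$ be a Stein affine bundle. Then $J\times_XZ$ is an affine bundle over $\mathbb P(\cF)$. It is closed in a vector bundle over $Z$, so it is Stein, and so are its restrictions to closed subspaces.

(3) Let $Z\to Y$ be Stein and given by \eqref{eq:ext}. Let $Z'\subset q_*W$ be the inverse image of the section $1$ of $q_*\cO_Y$. This is an affine bundle over $X$. Evaluation gives a surjective morphism $q^*Z'\to Z$ of affine bundles over $Y$. So $q^*Z'$ is an affine bundle over $Z$, and it is Stein. The map $q^*Z'\to Z'$ is finite and surjective, so $Z'$ is Stein too.
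\end{proof}

\subsection{Surfaces of algebraic dimension zero}

Let $X$ be a compact K\"ahler surface of algebraic dimension zero. Its minimal model $X_0$ is either a torus without curves or a K3 surface. In the second case $\mathrm{NS}(X_0)$ is negative definite, and the curves on $X_0$ form finitely many ADE configurations \cite{BHPV}.

Contracting all curves gives a morphism $X\to X_1$ onto a normal surface without curves, with at most rational double points. A bimeromorphic map between normal surfaces without curves is an isomorphism. So $X$ is bimeromorphic to a finite quotient of a torus if and only if $X_1$ is such a quotient.

\begin{proof}[Proof of Theorem \ref{thm:surfaces}]
Assume first that $X_1=T/\Gamma$, with $T$ a torus and $\Gamma$ finite. Let $Y$ be the normalization of the main component of $X\times_{X_1}T$. The finite map $Y\to X$ is flat, because $Y$ is Cohen--Macaulay and $X$ is smooth.

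The map $\mu:Y\to T$ is a modification of a smooth surface. So $Y$ has rational singularities, and it is therefore $\mathbb Q$-factorial. As the exceptional curves have negative definite intersection matrix, some exceptional Cartier divisor is $\mu$-ample. Hence $Y$ embeds in $\mathbb P(\mathcal I)$ for a coherent sheaf $\mathcal I$ on $T$.

By Schuster's theorem \cite{Schu}, every coherent sheaf on a smooth compact complex surface is a quotient of a vector bundle. So $Y$ is a closed subspace of a projective bundle over $T$, and $X$ is very good by Lemma \ref{lem:good}.

\smallskip
Assume now that $X_1$ is not a quotient of a torus, so that $X_0$ is a K3 surface. Campana proved that a normal K3 surface either is a finite quotient of a torus, or has a smooth locus with finite fundamental group \cite[Corollaire 6.7]{Cam}. So there is a finite orbifold cover $X_2\to X_1$ whose smooth locus is simply connected.

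Let $\kappa$ be the orthogonal projection of a K\"ahler class of $X_0$ to $\mathrm{NS}(X_0)^\perp$. It lies in the positive cone and is zero on all curves, so it is nef with $\kappa^2>0$. By \cite{DP}, it contains a K\"ahler current with analytic singularities. On $X_1$ this current is smooth outside a finite set.

In a uniformizing chart at each point of this set and at each singular point, add to a local potential a small multiple of a cut-off of $\log|z|$. Then take the regularized maximum with $|z|^2-C$, for $C$ large. This produces an orbifold K\"ahler form on $X_1$ in the class $\kappa$. All reflexive sheaves of rank one on $X_1$ have degree zero for this form, because $\kappa$ is orthogonal to $\mathrm{NS}(X_0)$. Taking norms, we get the same statement on $X_2$.

Let $Z\to X$ be an affine bundle, given by \eqref{eq:ext}. Push $W$ forward to $X_1$, pull it back to $X_2$ and take the reflexive hull. The resulting sheaf is semistable of degree zero. Apply Theorem \ref{thm:tight} to it, with $A$ containing the points over which $X\to X_1$ is not an isomorphism. We obtain a nonconstant map $P\to X$ from a tight manifold on which $W$ becomes trivial.

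In this trivialization $\epsilon$ is a nonzero constant linear form. A constant section $v$ with $\epsilon(v)=1$ gives a nonconstant holomorphic map $P\to Z$. Hence $Z$ is not Stein.
\end{proof}

\subsection{Examples}

Let $X$ be a K3 surface or an irreducible hyperk\"ahler manifold. In its universal deformation, the projective fibres are dense and the very general fibre has trivial Picard group \cite{Huy}. The former are very good, while the latter are not, by Theorem \ref{thm:main}. This gives:

\begin{corollary}
Being very good is neither an open nor a closed condition in smooth families of compact K\"ahler manifolds.
\end{corollary}

A closed submanifold of a very good manifold is very good. Taking products of a K3 surface of Picard number zero with complex tori, we obtain:

\begin{corollary}
For all $n\geq2$ and $0\leq a\leq n-2$, there is a compact K\"ahler manifold of dimension $n$ and algebraic dimension $a$ that is not very good.
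\end{corollary}

\end{document}
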